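\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\def\e{\varepsilon}
\def\l{\lambda}
\def\R{\mathbf R}
\def\Z{\mathbf Z}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\AA{\mathcal A}
\def\D{\mathcal D}
\def\H{\mathcal H}
\def\I{\mathcal I}
\def\1{\mathbf 1}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{\sc High-contrast random composites in the plane: Anderson localisation throughout the micro-resonance bands}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study planar double-porosity composites whose soft inclusions have random stiffness. We prove that for a small period the spectrum is pure point throughout the micro-resonance bands, and that the eigenfunctions decay exponentially at a rate independent of the period. Neither strong disorder nor proximity to a band edge is assumed. The result includes frequencies at which the homogenised medium carries waves over arbitrarily many wavelengths. The main step is a non-perturbative proof that every planar short-range scattering network with time-reversal symmetry and independent uniform phases is an insulator.
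\end{abstract}

\section{Introduction}

Consider a stiff medium containing inclusions of size $\e$ and stiffness of order $\e^2$. The inclusions resonate at frequencies of order one. In the periodic case Zhikov \cite{Zh} showed that their effect on long waves is described by a function $\beta(\l)$ of the spectral parameter. Cherdantsev, Cherednichenko and Vel\v ci\'c \cite{CCV} built the corresponding theory for random media. They identified the limit of the spectra of the operators $\AA^\e=-\nabla\cdot A^\e\nabla$. They also divided it into a ``relevant'' part, which is the spectrum of the homogenised operator, and a remainder produced by atypical regions. These results locate the spectrum. They do not determine its type, and so do not say whether the composite transmits waves over long distances.

We answer this question in the plane for the \emph{micro-resonance bands}. These are the parts of the relevant spectrum that are swept out by the eigenvalues of individual inclusions and on which $\operatorname{Im}\beta(\l+i0)>0$. In natural examples they fill a half-line. The effective wave number there is proportional to $\sqrt{\beta(\l+i0)}$. When the argument of $\beta$ is small, scattering is weak and the medium looks like a good conductor. The scaling theory of Abrahams, Anderson, Licciardello and Ramakrishnan \cite{AALR} predicts that in two dimensions waves are localised even then. Theorem \ref{main} proves this prediction for small $\e$, with a localisation length bounded independently of $\e$.

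Let us compare this with earlier work. Figotin and Klein \cite{FK} and Stollmann \cite{St} proved localisation of classical waves near the edges of spectral gaps. For high-contrast media the closest result is that of Capoferri and T\"aufer \cite{CT}. They treat balls of random radii with a Lipschitz transition layer, under a thinness condition on the law, again near band edges. All these proofs start from the scarcity of spectrum near an edge, which is not available inside a band. The positivity of $\operatorname{Im}\beta$ in the limit of vanishing loss was analysed by Bouchitt\'e, Bourel and Manca \cite{BBM}. A recent preprint \cite{OAI} states that the Anderson model on $\Z^2$ with uniform site potentials has pure point spectrum at every disorder. That theorem concerns a lattice Schr\"odinger operator, whereas here each random parameter is a perturbation of infinite rank of the principal part. We do not use it. We have not seen its proof, and claim no priority for ideas that the two arguments may share.

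The randomness that we exploit is in the soft coefficient, a variant proposed at the end of \cite[Section 5.5]{CCV}. We do not treat purely geometric randomness, non-resonant pass bands, or higher dimensions.

The paper is arranged as follows. Section \ref{s:set} contains the setting, the main theorem and examples. Section \ref{s:net} is the core. It concerns a symmetric unitary matrix whose ports are closed with random phases. On average, closing a port acts on the transmission probabilities as the star--mesh transformation of a resistor network, so Ohm's law bounds the conductance from above. In the plane a wide annulus is therefore a weak link. A mean value identity for a holomorphic function shows that two weak links in series force a strict loss relative to Ohm's law. The losses at successive scales accumulate and drive the conductance to zero. In Section \ref{s:red} we approximate the composite by such a network on boxes whose size is a small negative power of $\e$. Section \ref{s:msa} passes to the whole plane by multiscale analysis \cite{FS,vDK} and spectral averaging \cite{SW,CH}. Two auxiliary lemmata are proved in the appendix.

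Several tools are borrowed. The replacement of a Cauchy variable by an absorber is due to Lloyd \cite{Ll}, and the use of absorbing probes as dephasing contacts to B\"uttiker \cite{Bu}. Our a priori bounds are of the kind used in the fractional moment method \cite{AENSS}. A comparison of conductances similar in spirit to Lemma \ref{ohm}(i) is known for the vertex-reinforced jump process \cite{Po}.

\section{Notation index}

\begin{itemize}\setlength\itemsep{0em}
\item[--] $|\cdot|$ is the maximum norm on $\Z^2$ and $\R^2$, and $\langle n\rangle=1+|n|$.
\item[--] $\square_n=n+[0,1)^2$. The box $\Lambda_L(n)$ is the interior of $\bigcup_{|n'-n|\le L}\square_{n'}$.
\item[--] $\|\cdot\|_p$ is the Schatten norm, so $\|\cdot\|_2$ is the Hilbert--Schmidt norm.
\item[--] $S_{XZ}$ is the block of a matrix $S$ with rows in $X$ and columns in $Z$. Functions are identified with diagonal matrices.
\item[--] Constants $C,c$ do not depend on $\e$, on the boxes, or on $\l\in\I$.
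\end{itemize}

\section{Problem setting and the main result}\label{s:set}

\subsection{The composite}

Fix $\delta_0\in(0,1/2)$ and finitely many bounded simply connected Lipschitz domains in $\R^2$, called shapes. Let $Y_j\subset[\delta_0,1-\delta_0]^2$, $j\in\Z^2$, be i.i.d.\ random sets, each the image of a shape under a rigid motion. Let $a_j$ be i.i.d.\ random variables, independent of these sets, with a bounded density $\varrho$ of compact support in $(0,\infty)$. Put $O_j=\e(j+Y_j)$ and $O^\e=\bigcup_jO_j$. Given a symmetric positive definite matrix $A_1$, set
\[
A^\e=A_1\ \text{ on }\R^2\setminus O^\e,\qquad A^\e=\e^2a_jI\ \text{ on }O_j .
\]
Let $\AA^\e$ be the self-adjoint operator in $L^2(\R^2)$ generated by the form $\int A^\e\nabla u\cdot\nabla\bar v$ on $H^1(\R^2)$. Its Dirichlet restriction to a box $\Lambda$ is denoted by $\AA^\e_\Lambda$.

With $-\Delta_Y$ the Dirichlet Laplacian on $Y$, Zhikov's function is
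\[
\beta(z)=z+z^2\,\E\int_{Y_0}(-a_0\Delta_{Y_0}-z)^{-1}\1 .
\]
For an eigenvalue $\nu$ of $-\Delta_Y$ let $P_\nu$ be the eigenprojection. We call $\nu$ \emph{bright} if $P_\nu\1\ne0$, and \emph{dark} otherwise. If $\varrho$ is Lipschitz near the points $\l/\nu$, then $\operatorname{Im}\beta(\l+i0)$ equals
\[
b(\l):=\pi\l^2\,\E\sum_{\nu\in\Sp(-\Delta_{Y_0})}\nu^{-1}\varrho(\l/\nu)\,\|P_\nu\1\|^2 .
\]

\begin{assumption}\label{ass}
The compact interval $\I\subset(0,\infty)$ is such that $b>0$ on $\I$ and, for every eigenvalue $\nu$ of every shape:
\begin{enumerate}\setlength\itemsep{0em}
\item[1)] $\varrho$ is Lipschitz in a neighbourhood of $\I/\nu$;
\item[2)] if $\nu$ is bright and $\I/\nu$ meets the support of $\varrho$, then $\nu$ is simple.
\end{enumerate}
\end{assumption}

\begin{theorem}\label{main}
Under Assumption \ref{ass} there exist $\e_0,m>0$ such that for each $\e\in(0,\e_0)$ the following holds almost surely. The interval $\I$ is contained in $\Sp(\AA^\e)$, and the spectrum in $\I$ is pure point. Every eigenfunction $\psi$ with eigenvalue in $\I$ satisfies
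\[
\|\psi\|_{L^2(\square_n)}\le C_\psi\,e^{-m|n|},\qquad n\in\Z^2 .
\]
\end{theorem}

\subsection{Examples}

Suppose that $\varrho$ is Lipschitz on $\R$ and positive exactly on $(a_-,a_+)$, and that there is a single shape, with eigenvalues $\nu_1<\nu_2<\dots$

\emph{Arbitrary shape.} The first eigenvalue is simple and bright. Hence the theorem applies to every compact interval in $(a_-\nu_1,\min\{a_+\nu_1,a_-\nu_2\})$.

\emph{Discs.} The bright eigenvalues of a disc are the radial ones, and they are simple. The ratio of two consecutive ones is less than $6$ and tends to $1$. Hence the theorem applies to all compact intervals in some half-line. If $a_+\ge6a_-$, this half-line is $(a_-\nu_1,\infty)$, so every frequency above the lowest resonance is covered.

\emph{Weak scattering.} Replacing the shape $Y$ by $sY$ and $a_j$ by $s^2a_j$ preserves Assumption \ref{ass} and turns $\beta(z)$ into $z+s^2(\beta(z)-z)$. For small $s$ the homogenised medium is almost transparent. The theorem applies for every $s\in(0,1]$.

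\section{Planar scattering networks}\label{s:net}

\subsection{Main result}

Let $J$ be a finite set of \emph{ports}. Each port has a position in $\Z^2$, and any number of ports may share a position. A region of the plane is identified with the set of ports lying in it. Let $S$ be a unitary matrix on $\ell^2(J)$ such that
\begin{equation}\label{hyp}
S=S^\top,\qquad \|S_{nn'}\|_{3/2}\le C_0e^{-c_0|n-n'|}\quad\text{for all positions }n\ne n' .
\end{equation}
Let $\Theta=\operatorname{diag}(\theta_x)$, where the $\theta_x$ are independent and uniform on the unit circle. In this section all estimates are uniform over networks with given $C_0,c_0$.

\begin{theorem}\label{net}
Let $V$ be an operator into $\ell^2(\{n\})$ and $U$ an operator defined on $\ell^2(\{n'\})$. Then for every $p$
\[
\E\|U\1_{\{n'\}}\Theta(1-S\Theta)^{-1}V\|_2^{1/2}\le C_p\langle n-n'\rangle^{-p}\bigl(\|U\|_2\|V\|_2\bigr)^{1/2}.
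\]
\end{theorem}

The proof is completed in Section \ref{ss:mult}.

\subsection{Closing ports}

To \emph{close} $Z\subset J$ means to feed the output at each $z\in Z$ back in, multiplied by $\theta_z$. With $X=J\setminus Z$, and with $\Theta$ restricted to $Z$, put
\[
M=(1-S_{ZZ}\Theta)^{-1},\qquad S^Z=S_{XX}+S_{XZ}\Theta MS_{ZX},\qquad V^Z=\1_XV+S_{XZ}\Theta M\1_ZV .
\]
These formulae come from eliminating unknowns in a linear system. Hence closing several sets in turn is the same as closing their union. Since $\Theta M=(\Theta^{-1}-S_{ZZ})^{-1}$, the matrix $S^Z$ is symmetric whenever $S$ is. When convenient we extend $S^Z$ by zero to $J\times J$.

\begin{lemma}\label{apr}
Let $S$ be any unitary matrix, and let $\Theta$ be any random diagonal unitary matrix whose law is invariant under multiplication by unimodular constants. Then $M$ exists almost surely, $S^Z$ is unitary on $\ell^2(X)$, and for deterministic $U,V$:
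\begin{enumerate}\setlength\itemsep{0em}
\item[(i)] $\E\,\Pi(S^Z)=\Pi(S_{XX})$ for every polynomial $\Pi$ in the matrix entries;
\item[(ii)] $\E\|S_{XZ}\Theta MV\|_2^2\le\|V\|_2^2$;
\item[(iii)] $\E\|U\Theta MV\|_2^{1/2}\le C(\|U\|_2\|V\|_2)^{1/2}$, with an absolute constant $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replace $\Theta$ by $\zeta\Theta$ with $|\zeta|\le1$. It suffices to average over $|\zeta|=1$. The inverse $M$ exists for $|\zeta|<1$ and at all but finitely many points of the circle. For an input $v$ on $X$ put $y=MS_{ZX}v$. Then $S(v,\zeta\Theta y)=(S^Zv,y)$, so
\[
\|S^Zv\|^2=\|v\|^2-(1-|\zeta|^2)\|y\|^2 .
\]
Thus $S^Z$ is unitary on the circle, and is bounded and holomorphic in the disc. The mean value property gives (i).

For $v\in\ell^2(Z)$ and $y=Mv$ we have
\[
2\operatorname{Re}(Mv,v)-\|v\|^2=\|y\|^2-\|\zeta S_{ZZ}\Theta y\|^2\ge0 .
\]
On the circle the right-hand side equals $\|S_{XZ}\Theta y\|^2$. The left-hand side is harmonic and equals $\|v\|^2$ at $\zeta=0$. Fatou's lemma gives (ii).

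The holomorphic function $\phi=(Mv,v)$ has non-negative real part, so $|\phi|^{1/2}\le\sqrt2\operatorname{Re}\phi^{1/2}$. Hence $\E|\phi|^{1/2}\le\sqrt2\|v\|$. By polarisation and homogeneity, $\E|(Mv,v')|^{1/2}\le C(\|v\|\|v'\|)^{1/2}$. Take $v=Vg$ and $v'=U^*g'$, with independent standard Gaussian vectors $g,g'$. For any matrix $N$ the Gaussian average of $|(Ng,g')|^{1/2}$ is at least $c\|N\|_2^{1/2}$, by the equivalence of Gaussian moments. This proves (iii) with $M$ in place of $\Theta M$. To conclude, use (ii) and the identity
\[
\Theta M=S_{ZZ}^*(M-1)+S_{XZ}^*S_{XZ}\Theta M .\qedhere
\]
\end{proof}

We return to symmetric $S$ and independent uniform phases. Regard $c_{xy}=|S_{xy}|^2$ as conductances and put $c(F,F')=\sum_{x\in F,\,y\in F'}c_{xy}$. For real functions $f,h$ define
\begin{equation}\label{dir}
\D(f,h)=\tfrac12\sum_{x,y}c_{xy}(f_x-f_y)(h_x-h_y)=\tr(fh)-\tr(fShS^{-1}).
\end{equation}
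The second equality holds because $(c_{xy})$ is symmetric and stochastic. Write $\D(h)=\D(h,h)$, and let $\D_A(h)$ be the same sum restricted to $x,y\in A$. A superscript $Z$ indicates that a quantity is computed from $S^Z$. If $h$ depends only on the position, then \eqref{hyp} and telescoping give
\begin{equation}\label{bare}
\D(h)\le C\sum_{|n-n'|=1}(h(n)-h(n'))^2 .
\end{equation}

\begin{lemma}\label{ohm}
(i) For all $Z$ and $h$ one has $\E\D^Z(h)\le\D(h)$.

(ii) If $F,F'$ are disjoint and $Z\subset F\cup F'$, then
\[
\E\,c^Z(F,F')\le c(F,F'),\qquad \E\|(S^Z-S^{Z\cap F})\1_F\|_2^2\le2c(F,F').
\]
\end{lemma}

\begin{proof}
Close a single port $z$, and let $\gamma=1-|S_{zz}|^2=\sum_{x\ne z}c_{xz}$. If $\gamma=0$, the other entries do not change. Otherwise $S_{xy}$ acquires the term $S_{xz}S_{zy}\xi$, where $\xi=\theta_z/(1-S_{zz}\theta_z)$. Since $\E\xi=0$ and $\E|\xi|^2=1/\gamma$, we obtain the star--mesh formula
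\[
\E\,c^{\{z\}}_{xy}=c_{xy}+c_{xz}c_{zy}/\gamma .
\]
In expectation, the contribution $\sum_{x\ne z}c_{xz}(h_x-h_z)^2$ to $\D(h)$ is therefore replaced by its minimum over $h_z$. If $z\in F'$, then $c(F,F')$ loses $c(F,\{z\})$ and gains at most this amount in expectation. The case $z\in F$ is symmetric. Induction gives (i) and the first bound in (ii).

For the second bound, condition on $S^{Z\cap F}$ and close $Z\cap F'$. In the columns $F$, the deleted entries have squared norm $c^{Z\cap F}(F,Z\cap F')$. By Lemma \ref{apr}(ii), the same quantity bounds the expected squared change of the remaining entries. Now apply the first bound.
\end{proof}

\subsection{A strict loss of conductance}

The following lemma is the key point. Suppose that $A$ communicates with $B$ essentially only through a set $W$, which is weakly coupled to both. Then closing $W$ and $A$ removes a fixed proportion of the energy inside $A$.

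\begin{lemma}\label{gain}
Let $S$ be a symmetric unitary matrix on a disjoint union $A\cup W\cup B$. Let $0\le h\le1$, and let $\omega$ be the oscillation of $h$ on $A$. If $g:=c(W,A\cup B)\le1/2$, then
\[
\E\D^{A\cup W}(h)\le\D(h)-\tfrac25\D_A(h)+\omega^2g+2c(A,B).
\]
\end{lemma}

\begin{proof}
After subtracting a constant, $|h|\le\omega$ on $A$ and $|h|\le1$ everywhere. Put $f=h\1_A$, and let $T$ be the compression of $S$ to $A\cup B$. The matrix $1-T^*T$ is non-negative and has trace $g$. Hence
\[
|\det T|\ge2^{-1/2},\qquad\|T^{-1}\|\le\sqrt2,\qquad\|T^{-1}-T^*\|_1\le\sqrt2\,g .
\]
Close $W$ and let $\mathcal J=\D^W(f,h)$. By \eqref{dir} and Cramer's rule, $\mathcal J\det S^W$ is a polynomial in the entries of $S^W$. Since $|\det S^W|=1$, Lemma \ref{apr}(i) gives
\[
\E|\mathcal J|\ge|\det T|\,|\mathcal J_0|,\qquad \mathcal J_0=\tr(f^2)-\tr(fThT^{-1}).
\]
On $A\cup B$ we have $h=f+h\1_B$, so
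\[
\mathcal J_0=\D(f)-\tr\bigl(fTf(T^{-1}-T^*)\bigr)-\tr\bigl(fT_{AB}\,h\,(T^{-1})_{BA}\bigr).
\]
The second term has modulus at most $\sqrt2\omega^2g$. The identity $[T^{-1},\1_A]=-T^{-1}[T,\1_A]T^{-1}$ gives $\|(T^{-1})_{BA}\|_2\le2\sqrt{2c(A,B)}$. So the third term has modulus at most $2\sqrt2\,c(A,B)$. Therefore
\begin{equation}\label{fluct}
\E|\mathcal J|\ge2^{-1/2}\D(f)-\omega^2g-2c(A,B).
\end{equation}
The function $h'=h-\frac12(\operatorname{sign}\mathcal J)f$ agrees with $h$ on $B$ and does not depend on the phases in $A$. We apply Lemma \ref{ohm}(i) twice, first conditionally on the phases in $W$:
\[
\E\D^{A\cup W}(h)\le\E\D^W(h')\le\E\bigl[\D^W(h)-|\mathcal J|+\tfrac14\D^W(f)\bigr]\le\D(h)-\E|\mathcal J|+\tfrac14\D(f).
\]
The claim follows from \eqref{fluct} and $\D(f)\ge\D_A(h)$.
\end{proof}

\subsection{The conductance of an annulus}

\begin{proposition}\label{ann}
Let $\mathcal N_R=\{3R<|x|\le6R\}$. Then, uniformly over networks satisfying \eqref{hyp},
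\[
\E\,c^{\mathcal N_R}\bigl(\{|x|\le3R\},\{|x|>6R\}\bigr)\to0\qquad\text{as }R\to\infty .
\]
\end{proposition}

\begin{proof}
Let $h$ equal $1$ for $|x|\le4R$, vanish for $|x|\ge5R$, and be affine in $|x|$ in between. The quantity to be estimated is $\E\D^{\mathcal N_R}(h)$. By \eqref{bare}, $\D(h)\le C$.

\emph{Step 1: scales.} Fix large integers $K$ and $k_*$. Terms $o(1)$ refer to $R\to\infty$ with these integers fixed. Put
\[
w=\lfloor R/(4(32K^2)^{k_*})\rfloor,\qquad L_k=(32K^2)^kw,\quad0\le k\le k_* .
\]
Let $v$ be uniform in $[0,L_{k_*})^2\cap\Z^2$ and independent of the phases. Consider the grid of strips
\[
\Gamma_k=\{x:\ (x_i-v_i)\bmod L_k<w\ \text{ for }i=1\text{ or }i=2\}.
\]
The sets $Z_k=\mathcal N_R\setminus\Gamma_k$ increase with $k$, and $Z_0=\emptyset$. Put $\Phi_k=\E\D^{Z_k}(h)$. We shall prove that
\begin{equation}\label{rec}
\Phi_{k+1}\le\Bigl(1-\frac1{160K^4}\Bigr)\Phi_k+\frac{C}{K^4\log K}+o(1),
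\end{equation}
with $C$ independent of $K$ and $k_*$. Lemma \ref{ohm}(i) gives $\E\D^{\mathcal N_R}(h)\le\Phi_{k_*}$. Hence the proposition follows by sending $R$, $k_*$ and $K$ to infinity, in this order.

\emph{Step 2: one cell.} Fix $k$ and $v$, and write $L=L_k$ and $r=8L$, so that $L_{k+1}=4K^2r$. The complement of $\Gamma_{k+1}$ consists of square cells. The number of cells contained in $\mathcal N_R$ is at most $C(R/L_{k+1})^2$, which is bounded in $R$. Starting with $Z_k$ closed, we treat these cells one at a time. In the cell with centre $o$ we close the square $\{|x-o|\le K^2r\}$.

Let $Z$ consist of all ports closed before the current cell is treated, together with the two annuli
\[
\{2r<|x-o|\le Kr\},\qquad\{2Kr<|x-o|\le K^2r\}.
\]
Divide the remaining ports into $A\subset\{|x-o|\le2r\}$, $W\subset\{Kr<|x-o|\le2Kr\}$ and $B\subset\{|x-o|>K^2r\}$. Put $A'=\{|x-o|\le r\}$ and $g=c^Z(W,A\cup B)$.

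Each of the annuli $\{r<|x-o|\le2r\}$ and $\{Kr<|x-o|\le2Kr\}$ contains a rectangular frame around $o$, made of strips of $\Gamma_k$ and disjoint from $Z$. The inside and the outside of a frame are at distance at least $w$. By \eqref{hyp}, the conductance $c$ between them is exponentially small in $R$. Lemma \ref{ohm}(ii) for the outer frame gives $\E c^Z(A,B)=o(1)$.

Let $F$ be the inside of the inner frame, and define
\[
e=\D_{A'}^{Z\cap F}(h),\qquad\hat g=c^{Z\setminus F}(W,J\setminus W).
\]
These two variables are independent. Note that $Z\cap F=Z_k\cap F$. Lemma \ref{ohm}(ii) for the inner frame gives
\begin{equation}\label{loc}
\D^Z_A(h)\ge\tfrac12e-\rho,\qquad e\ge\tfrac12\D^{Z_k}_{A'}(h)-\rho,\qquad g\le2\hat g+\rho,
\end{equation}
where $\rho\ge0$ and $\E\rho$ is exponentially small in $R$.

Now take the function that equals $1$ for $Kr<|x-o|\le2Kr$, vanishes for $|x-o|\le2r$ and for $|x-o|>K^2r$, and is affine in $\log|x-o|$ on the two closed annuli. Applying Lemma \ref{ohm}(i) and \eqref{bare} to it, we get
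\begin{equation}\label{weak}
\E g,\ \E\hat g\le\delta:=C/\log K .
\end{equation}
This is where dimension two is essential. We take $K$ so large that $\delta\le1/8$.

\emph{Step 3: truncation.} For the moment write $Z'=Z\cap F$, $X'=J\setminus Z'$ and $\Delta=S^{Z'}-S_{X'X'}$. Then $\|\Delta\|\le2$ and $e\le CR^2+2\|\Delta\|_2^2$. By \eqref{hyp}, $\|S_{Z'X'}\|_{3/2}\le CR^2$. Hence for every integer $s\ge1$ there is a deterministic orthogonal projection $\Pi$ of rank at most $s$ with
\[
\|S_{Z'X'}(1-\Pi)\|_2^2\le CR^4s^{-1/3}.
\]
By Lemma \ref{apr}(ii), the same bound holds for $\E\|\Delta(1-\Pi)\|_2^2$, while $\|\Delta\Pi\|_2^2\le4s$. Taking $s=\lceil R^{15}\rceil$, we find that $\E(e-t)_+=o(1)$ for some $t\le CR^{15}$. By independence, \eqref{loc} and \eqref{weak},
\[
\E\bigl[e\1_{\{g\le1/2\}}\bigr]\ge\E\bigl[(e\wedge t)(1-2g)\bigr]\ge(1-4\delta)\E(e\wedge t)-2t\,\E\rho\ge\tfrac12\E e-o(1).
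\]

Closing the two annuli does not increase the expected energy of $h$. To close $A\cup W$, we apply Lemma \ref{gain} to $S^Z$ if $g\le1/2$, and Lemma \ref{ohm}(i) otherwise. Here $\omega\le4r/R$. By \eqref{loc} and the last display, the treatment of the cell lowers the expected energy by at least
\begin{equation}\label{cell}
\tfrac1{20}\,\E\D_{A'}^{Z_k}(h)-16\,\delta r^2/R^2-o(1).
\end{equation}

\emph{Step 4: summation.} Once all cells are treated, we close the rest of $Z_{k+1}$, which again does not increase the expected energy. Summed over the cells, the second terms in \eqref{cell} amount to at most $C\delta K^{-4}$.

Pairs with $|x-y|>2L$ contribute $o(1)$ to $\Phi_k$. Indeed, if $h_x\ne h_y$, then one of the two ports lies in $\{|x|\le6R\}$, and they are separated by a whole strip of $\Gamma_k$. For each of the boundedly many strips needed, apply Lemma \ref{ohm}(ii). The two sets are the part of $\{|x|\le6R\}$ on one side of the strip and the whole of the other side.

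Next condition on $v\bmod L$, which determines $Z_k$. The lattice of cell centres is then shifted by a uniform element of $L\Z^2/L_{k+1}\Z^2$. A pair with $|x-y|\le2L$ lies in $A'$ whenever $|x-o|\le6L$. Such a centre $o$ exists with probability at least $12^2/(32K^2)^2\ge K^{-4}/8$. If $h_x\ne h_y$, the corresponding cell lies in $\mathcal N_R$, since $L_{k+1}\le R/4$. Hence the first terms in \eqref{cell}, summed over the cells and averaged over $v$, amount to at least $\Phi_k/(160K^4)-o(1)$. This proves \eqref{rec}.
\end{proof}

\subsection{Proof of Theorem \ref{net}}\label{ss:mult}

Assume that $n=0$ and $\|U\|_2=\|V\|_2=1$. By Lemma \ref{apr}(iii) we may assume that $D=|n'|$ is large. Call a quantity negligible if it is $O(D^{-p})$ for every $p$. Put
\[
R_k=6^k\sqrt D,\qquad Z_k=\{|x|\le R_k\},\qquad \mu_k=\E\|V^{Z_k}\|_2^{1/2}.
\]
By Lemma \ref{apr}(ii), $\mu_0\le1$.

We pass from $Z_k$ to $Z_{k+1}$ by closing first $\mathcal N_{R_k}$ and then $W=\{R_k<|x|\le3R_k\}$. Let $S'$ and $V'$ correspond to the intermediate set $Z_k\cup\mathcal N_{R_k}$, and let $B=\{|x|>6R_k\}$. Lemma \ref{apr}(iii), applied to the phases in $W$, gives
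\begin{equation}\label{step}
\mu_{k+1}\le\E\|\1_BV'\|_2^{1/2}+C\,\E\bigl(\|S'_{BW}\|_2\|V'\|_2\bigr)^{1/2}.
\end{equation}
Let $F=\{|x|>3R_k\}$. Since $\1_FV^{Z_k}=S_{FZ_k}\Theta MV$, the quantity $\E\|\1_FV^{Z_k}\|_2^{1/2}$ is negligible by \eqref{hyp} and Lemma \ref{apr}(iii). Conditionally on the phases in $Z_k$, Lemma \ref{apr}(ii) bounds the expectations of $\|\1_BV'\|_2^2$ and $\|V'\|_2^2$ by $2\|\1_FV^{Z_k}\|_2^2$ and $2\|V^{Z_k}\|_2^2$, respectively. In particular, the first term in \eqref{step} is negligible.

Let $g_k$ be the conductance in Proposition \ref{ann} with $R=R_k$. It is independent of the phases in $Z_k$. By Lemma \ref{ohm}(ii), $\|S'_{BW}\|_2^2\le2g_k+\rho$, where $\rho\ge0$ and $\E\rho$ is negligible. H\"older's inequality, applied conditionally on the phases in $Z_k$, turns \eqref{step} into
\[
\mu_{k+1}\le C(\E g_k)^{1/4}\mu_k+\text{negligible}.
\]
By Proposition \ref{ann}, $\sup_k\E g_k\to0$ as $D\to\infty$. The largest $k$ with $R_k<D$ is at least $c\log D$, so $\mu_k$ is negligible for this $k$. Finally, with $X=J\setminus Z_k$,
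\[
\1_X(1-S\Theta)^{-1}V=(1-S^{Z_k}\Theta|_X)^{-1}V^{Z_k}.
\]
Lemma \ref{apr}(iii) for the phases in $X$ bounds the expectation in the theorem by $C\mu_k$. \qed

\section{From the composite to a network}\label{s:red}

A dilation by the factor $\e\lceil1/\e\rceil\in[1,2)$ changes the period and multiplies $A_1$ by a number in $(1/4,1]$. Our estimates are uniform in this number. We may therefore assume that $1/\e$ is an integer, so that each $\square_n$ is a union of cells $\e\square_j$. Throughout this section $\l\in\I$, $\Lambda$ is a box of radius $L\ge1$, $\e$ is small, and
\[
\eta=\e^{1/1000}.
\]

\subsection{Elimination of the soft component}

Let $\H$ be the subspace of $H^1_0(\Lambda)$ formed by functions harmonic in the inclusions. For $\psi\in H^1$ let $\tilde\psi$ be the harmonic extension of its restriction to the stiff component. By the extension theorem \cite[Section 3.2]{CCV}, $\|\nabla\tilde\psi\|_{L^2(O_j)}\le C\|\nabla\psi\|_{L^2(\e\square_j\setminus O_j)}$. Hence the form
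\[
\mathfrak a(u,v)=\int_{\Lambda\setminus O^\e}A_1\nabla u\cdot\nabla\bar v
\]
is equivalent on $\H$ to the Dirichlet integral. Put $T_j=-\e^2\Delta_{O_j}$. Almost surely $\l\notin\Sp(a_jT_j)$ for all $j$. If $\psi\in H^1(\Lambda)$ solves $-\nabla\cdot A^\e\nabla\psi=\l\psi$, then
\begin{equation}\label{soft}
\psi-\tilde\psi=\l(a_jT_j-\l)^{-1}\tilde\psi\quad\text{in }O_j ,
\end{equation}
and $q(\tilde\psi,v)=0$ for all $v\in\H$, where
\[
q(u,v)=\int_\Lambda\bigl(A^\e\nabla u\cdot\nabla\bar v-\l u\bar v\bigr)-\l^2\sum_j\bigl((a_jT_j-\l)^{-1}u,v\bigr)_{L^2(O_j)} .
\]
We identify forms with operators by means of the $H^1$ inner product, and write $G_\Lambda$ for the inverse of $q$ on $\H$. The same elimination shows that $G_\Lambda f$ is the harmonic extension of the solution of the full problem with right-hand side $v\mapsto(f,\tilde v)_{H^1}$. Since $A^\e\ge c\e^2$,
\begin{equation}\label{crude}
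\|G_\Lambda\|\le C\e^{-2}\bigl(1+\dist(\l,\Sp\AA^\e_\Lambda)^{-1}\bigr).
\end{equation}

Resonant inclusions create logarithmic peaks, so the $H^1$ norm is too strong for estimates uniform in $\e$. We define a weaker local norm. Let $\vartheta$ be the piecewise linear function on $\R$ with $\vartheta(0)=0$ that is constant on the intervals $\e(k+[\delta_0,1-\delta_0])$, $k\in\Z$, and has slope $1/(2\delta_0)$ elsewhere. Products of translates and reflections of $\vartheta|_{[0,1]}$ give a cut-off function $\chi$ for $\Lambda$. It vanishes on $\partial\Lambda$, equals $1$ except on the outer layer of unit squares, and is constant on each inclusion. Then
\[
q(\chi u,v)-q(u,\chi v)=\int A_1\nabla\chi\cdot(u\nabla\bar v-\bar v\nabla u).
\]
On a given square $\square_n$ there are eight possibilities for a non-constant $\chi$. Each defines, through the last integral, a skew-adjoint operator $\mathcal C$ on $H^1(\square_n)$. The embedding $\iota:H^1(\square_n)\to L^2(\square_n)$ has singular values $O(k^{-1/2})$, so $\|\mathcal C\|_3\le C$. Let $E_n$ be restriction to $\square_n$ followed by $(\iota^*\iota+\sum|\mathcal C|)^{1/2}$. Then
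\[
\|E_n\|_6\le C,\qquad\|u\|_{L^2(\square_n)}\le\|E_nu\|,\qquad|(\mathcal Cu,v)|\le\|E_nu\|\|E_nv\| .
\]
Put $G_\Lambda(n,n')=\|E_nG_\Lambda E_{n'}^*\|$ and $\phi_\psi(n)=\|E_n\tilde\psi\|$. Suppose that $\psi$ is a solution in $\Lambda=\Lambda_L(n_0)$ and $|n-n_0|<L$. Applying $G_\Lambda$ to the equation for $\chi\tilde\psi$, we obtain
\begin{equation}\label{SL}
\phi_\psi(n)\le\sum_{|n'-n_0|=L}G_\Lambda(n,n')\,\phi_\psi(n').
\end{equation}

\begin{proposition}\label{fin}
If $L\le\eta^{-1/50}$, then for all $p,t>0$ and all squares $\square_n,\square_{n'}$ of $\Lambda$,
\[
\P\bigl(G_\Lambda(n,n')>t+\eta\bigr)\le C_p\,t^{-1/2}\langle n-n'\rangle^{-p}+CL^2\eta .
\]
\end{proposition}

\subsection{Proof of Proposition \ref{fin}}

\emph{Step 1: Cauchy variables.} For an eigenvalue $\nu$ of $Y_j$ put $s_\nu=\varrho(\l/\nu)/C_1$. If $C_1$ is a large constant, then by Assumption \ref{ass} the tent functions
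\[
a\mapsto C_1(s_\nu-|a-\l/\nu|)_+
\]
have separated supports and lie below $\varrho$. Near each point $\l/\nu$ the remainder of $\varrho$ is at most $2C_1|a-\l/\nu|$. We enlarge the probability space and sample $a_j$ from the resulting mixture. Call $j$ \emph{active} if $a_j$ is drawn from one of the tents. Given $Y_j$, the tent of $\nu$ has probability $C_1s_\nu^2$.

For an active $j$ we have $a_j=\l/\nu+s_\nu\xi$, where $\xi$ has density $(1-|\xi|)_+$. The variable $\tau_j=\cot(\pi(\xi-\xi|\xi|/2))$ is standard Cauchy, and $1/\xi=\pi\tau_j+O(1)$. Let $P_j$ be the eigenprojection of $T_j$ for $\nu$, and let $\gamma_j=\pi\l^2/(\nu s_\nu)$. For inactive $j$ put $\gamma_j=0$ and $P_j=0$. On $L^2(\e\square_j)$ define
\[
B_j=\l+\l^2(a_jT_j-\l)^{-1}\1_{O_j}-\gamma_j\tau_jP_j .
\]
For active $j$ one has $\|B_j\|\le C/s_\nu$. Together with the bound on the remainder of $\varrho$, this gives
\[
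\P(\|B_j\|>x)\le Cx^{-2},\qquad\E\gamma_j^2\le C,\qquad\e^{-2}\E\,\gamma_j(P_j\1,\1)=b(\l).
\]

Choose a real orthonormal basis of the range of each $P_j$. Let $\hat\ell u$ be the vector of coordinates of $(\sqrt{\gamma_j}P_ju)_j$, and let $\ell u$ be its part corresponding to bright eigenvalues. By Assumption \ref{ass}, $\ell$ has exactly one coordinate for each such inclusion. This coordinate is a port, with position $n$ if $O_j\subset\square_n$. Let $\ell_n$ and $\hat\ell_n$ be the parts located in $\square_n$.

We apply Lemma \ref{avg} to $B_j$, to $\gamma_jP_j$, and to the bright part of $\gamma_jP_j$. We also use \eqref{sob} and Markov's inequality for $\e^2\sum\gamma_j$. Outside an event of probability $CL^2\eta$, on every $H^1(\square_n)$ we obtain
\begin{gather}
\textstyle\sum_jB_j=b_0\,\iota^*\iota+O(\e^{1/9}),\label{ev1}\\
\ell_n^*\ell_n,\ \hat\ell_n^*\hat\ell_n=b(\l)\,\iota^*\iota+O(\e^{1/9}),\qquad\|\hat\ell_n\|_2^2\le C\eta^{-2},\label{ev2}
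\end{gather}
where $b_0$ is real and bounded. We may also assume that $\sum_j\gamma_j^2\le N/\eta$, where $N\le CL^2\e^{-2}$ is the number of cells in $\Lambda$.

The last bound and \eqref{ev2} depend only on the sets $Y_j$ and on the choice of tents. In Steps 2 and 3 we condition on such data. The $\tau_j$ are then independent standard Cauchy variables. Define
\[
q^0=\mathfrak a-b_0(\cdot,\cdot)_{L^2}-\ell^*\tau\ell,\qquad q^1=\mathfrak a-b_0(\cdot,\cdot)_{L^2}-\hat\ell^*\tau\hat\ell ,
\]
and denote their inverses on $\H$ by $G^0$ and $G^1$. Under \eqref{ev1}, $\|q-q^1\|\le C\e^{1/9}$.

\emph{Step 2: the network.} Replace each $\tau_j$ in $q^0$ by $i$. By \eqref{ev2}, the resulting form is within $C\e^{1/9}$ of $\mathfrak a-(b_0+ib(\l))(\cdot,\cdot)_{L^2}$. Since $b\ge c>0$ on $\I$, its modulus on the diagonal is at least $c\|u\|^2_{H^1}$. Its inverse $G$ is therefore bounded uniformly.

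The weights $\exp(\pm\kappa\vartheta(x_k))$, $k=1,2$, are constant on the inclusions. Conjugation by them preserves $\H$ and changes the form by $O(\kappa)$. Fixing a small $\kappa$, we see that the blocks of $G$ between the squares $\square_n$ and $\square_{n'}$ have norm at most $Ce^{-c|n-n'|}$. This is the Combes--Thomas argument.

By \eqref{ev2}, the eigenvalues $\sigma_k$ of $\ell_n^*\ell_n$ satisfy $\sigma_k\le C\max\{1/k,\e^{1/9}\}$. Thus
\[
\|\ell_n\|_3^3=\sum_k\sigma_k^{3/2}\le C+C\e^{1/18}\eta^{-2}\le C .
\]
Put $S=1+2i\,\ell G\ell^*$. This matrix is symmetric, because the underlying forms are real and symmetric. It is unitary, because $G-G^*=2iG^*\ell^*\ell G$. H\"older's inequality for Schatten norms gives \eqref{hyp}, and also
\begin{equation}\label{src}
\|\ell_{n'}GE_n^*\|_2+\|E_nG\ell_{n'}^*\|_2\le Ce^{-c|n-n'|},
\end{equation}
with constants independent of $\e$ and $L$. The phases $\theta_j=(\tau_j-i)/(\tau_j+i)$ are independent and uniform. Since $(\tau-i)^{-1}-\ell G\ell^*=(\Theta^{-1}-S)/(2i)$, the resolvent identity gives
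\begin{equation}\label{krein}
G^0=G+2i\,G\ell^*\Theta(1-S\Theta)^{-1}\ell G .
\end{equation}
Decompose $\ell$ according to position, and use \eqref{src}, Theorem \ref{net} and the subadditivity of the square root. This yields
\begin{equation}\label{lloyd}
\E\|E_nG^0E_{n'}^*\|^{1/2}\le C_p\langle n-n'\rangle^{-p}.
\end{equation}
Formula \eqref{krein} has an exact analogue for $G^1$, with $\hat\ell$ in place of $\ell$ and with some phases repeated. Lemma \ref{apr}(iii) applies in both cases and gives $\E\|G^k\|^{1/2}\le CL\eta^{-1}$ for $k=0,1$. Hence, with probability at least $1-C\eta$,
\begin{equation}\label{norms}
\|G^0\|,\ \|G^1\|\le\eta^{-5}.
\end{equation}

\emph{Step 3: dark modes.} In this step sums run over active inclusions with a dark eigenvalue. For these, the Poincar\'e inequality shows that the map $u\mapsto(P_ju)_j$ has norm at most $C\e$ on $\H$. Its rank is at most $CN$. The numbers $y_j=\|P_jG^0E_{n'}^*\|_2$ are independent of the dark $\tau_j$. Since $\|E_{n'}\|_6\le C$, they satisfy
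\[
\Bigl(\sum y_j^2\Bigr)^{1/2}\le CN^{1/3}\e\|G^0\| .
\]
The Cauchy law obeys $\E\min\{s^2\tau_j^2,1\}\le Cs$ for $s\ge0$. Hence, with probability at least $1-C\eta$,
\[
\Bigl(\sum\gamma_j^2\tau_j^2y_j^2\Bigr)^{1/2}\le\eta^{-1}\sum\gamma_jy_j\le C\eta^{-3/2}N^{5/6}\e\|G^0\| .
\]
The resolvent identity and \eqref{norms} now give
\[
\|E_n(G^1-G^0)E_{n'}^*\|\le C\eta^{-23/2}N^{5/6}\e^2\le C\eta^{-12}\e^{1/3}\le\eta/2 .
\]
Finally, under \eqref{ev1} and \eqref{norms} a Neumann series gives $\|G_\Lambda-G^1\|\le C\e^{1/9}\eta^{-10}\le\eta/2$. The proposition follows from \eqref{lloyd} and Markov's inequality. \qed

\section{Proof of Theorem \ref{main}}\label{s:msa}

\subsection{Exponential decay at a fixed frequency}

Fix $\l\in\I$. By a solution we mean a solution of $-\nabla\cdot A^\e\nabla\psi=\l\psi$. For a solution in $\Lambda_L(n)$ put $\phi=\phi_\psi$ and $\phi_\partial=\max_{|n'-n|=L}\phi(n')$. Let $\alpha$ be a large absolute constant. We call the box
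\begin{itemize}\setlength\itemsep{0em}
\item[--] \emph{non-resonant} if $\max_{|n'-n|\le L}\phi(n')\le L^\alpha\phi_\partial$ for all solutions;
\item[--] \emph{$m$-good} if $\phi(n)\le e^{-mL}\phi_\partial$ for all solutions, and \emph{$m$-bad} otherwise.
\end{itemize}
Both properties depend only on the medium inside the box.

For large $L$, uniformly in small $\e$, a box is resonant with probability at most $L^{-30}$. If $L\le\eta^{-1/50}$, this follows from \eqref{SL} and Proposition \ref{fin}, since then $L^2\eta\le L^{-48}$. Otherwise $\e^{-1}\le L^{50000}$, and it follows from \eqref{SL}, \eqref{crude} and Lemma \ref{weg}(ii), provided that $\alpha$ is large enough.

Choose a large integer $L_0$ and put $m_0=4\alpha L_0^{-1}\log L_0$. Apply \eqref{SL} and Proposition \ref{fin} with $t=L_0^{-4\alpha-2}$ and $p=2\alpha+20$. For all $\e<\e_0(L_0)$, a box of radius $L_0$ is then $m_0$-bad with probability at most $L_0^{-13}$. Define
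\[
L_{k+1}=\lfloor L_k^{3/2}\rfloor,\qquad m_{k+1}=m_k\Bigl(1-\frac{8L_k}{L_{k+1}}\Bigr)-\frac{2\alpha\log L_{k+1}}{L_{k+1}} .
\]
For large $L_0$ we have $m_k\ge m_0/2$, and hence $(3L_k)^\alpha e^{-m_kL_k}\le1/2$. We claim that
\begin{equation}\label{msa}
\P\bigl(\Lambda_{L_k}(n)\text{ is $m_k$-bad}\bigr)\le L_k^{-13}\qquad\text{for all }k .
\end{equation}

Assume \eqref{msa} for $k$, and write $L=L_k$, $L'=L_{k+1}$, $m=m_k$. Call $n$ \emph{interior} if $|n|\le L'-3L$. Call it \emph{bad} if in addition $\Lambda_L(n)$ is $m$-bad. By independence, the following hold outside an event of probability $CL'^4L^{-26}+CL'^2L^{-30}\le L'^{-13}$:
\begin{itemize}\setlength\itemsep{0em}
\item[--] any two bad points are at distance at most $2L$;
\item[--] $\Lambda_{L'}(0)$ is non-resonant, and so is $\Lambda_{3L}(n)$ for every interior $n$.
\end{itemize}
Take a solution in $\Lambda_{L'}(0)$. From an interior point that is not bad we can step to a point at distance $L$ where $\phi$ is at least $e^{mL}$ times larger.

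If there are bad points, let $n_*$ maximise $\phi$ among them. Suppose that $\phi(n_*)>0$. There is a point at distance $3L$ from $n_*$ where $\phi\ge(3L)^{-\alpha}\phi(n_*)$. This point is not bad, and successive steps from it cannot reach a bad point, because $(3L)^\alpha e^{-mL}\le1/2$. They therefore leave the interior, which gives
\[
\phi(n_*)\le L'^{2\alpha}e^{-m(L'-6L-|n_*|)}\phi_\partial .
\]
If $\phi(0)>0$, steps from the origin either leave the interior or reach a bad point. In the second case $\phi(0)\le e^{-m(|n_*|-2L)}\phi(n_*)$. In both cases $\phi(0)\le L'^{2\alpha}e^{-m(L'-8L)}\phi_\partial$, which proves \eqref{msa}. Note that $m_0$ does not depend on $\e$.

Call $\l$ \emph{regular} for a given realisation if:
\begin{itemize}\setlength\itemsep{0em}
\item[--] for all large $k$, the boxes $\Lambda_{L_k}(n)$ with $2L_k\le|n|\le2L_{k+2}$ are $m_k$-good;
\item[--] $\dist(\l,\Sp(a_jT_j))\ge|j|^{-3}$ for all but finitely many $j$.
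\end{itemize}
By \eqref{msa}, the boundedness of $\varrho$ and the Borel--Cantelli lemma, each $\l\in\I$ is almost surely regular.

Let $\l$ be regular, and let $\psi$ be a solution in $\R^2$ whose local $L^2$ norms grow at most polynomially. By Caccioppoli's inequality, $\phi_\psi$ also grows at most polynomially. From a point with $L_{k+1}\le|n|<L_{k+2}$ we can make $\lfloor|n|/(2L_k)\rfloor$ steps through good boxes. Together with \eqref{soft}, this gives
\begin{equation}\label{decay}
\|\psi\|_{L^2(\square_n)}\le C_\psi\,e^{-m_0|n|/5}.
\end{equation}

\subsection{Pure point spectrum}

Let $\mathcal Z$ be the random set of irregular points of $\I$. By Fubini's theorem it is almost surely a Lebesgue null set. It does not change when a single $a_j$ is varied. We show that its spectral projection $\1_{\mathcal Z}(\AA^\e)$ vanishes almost surely.

Fix $j$, and freeze all variables except $a=a_j$. With $\mathcal T=\e\1_{O_j}\nabla$ and a reference value $a_*>0$, we have $\AA^\e(a)=\AA^\e(a_*)+(a-a_*)\mathcal T^*\mathcal T$ in the sense of forms. For $\operatorname{Im}z>0$ the bounded operator $\mathcal K(a)=\mathcal T(\AA^\e(a)-z)^{-1}\mathcal T^*$ has non-negative imaginary part, and
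\[
\mathcal K(a)=\mathcal K(a_*)\bigl(1+(a-a_*)\mathcal K(a_*)\bigr)^{-1}.
\]
This formula extends $\mathcal K$ holomorphically to $\operatorname{Im}a<0$, where $\operatorname{Im}\mathcal K(a)\ge0$ and $\|\mathcal K(a)\|\le|\operatorname{Im}a|^{-1}$. The Herglotz representation gives
\[
\int\operatorname{Im}(\mathcal K(a)v,v)\,da\le\pi\|v\|^2 .
\]
By Stone's formula, the average over $a_j$ of the measure $F\mapsto\|\1_F(\AA^\e)\mathcal T^*v\|^2$ has a bounded density. Letting $v$ range over a countable dense set, and $j$ over $\Z^2$, we obtain
\[
\1_{O^\e}\nabla\,\1_{\mathcal Z}(\AA^\e)=0\qquad\text{almost surely.}
\]
If the projection were non-zero, its range would contain a Weyl sequence for some $\l\in\I$. This contradicts Lemma \ref{weg}(i).

We now use the eigenfunction expansion theorem \cite{BS}. For a divergence-form operator with bounded, uniformly elliptic coefficients, it provides a non-zero solution with polynomially bounded local $L^2$ norms for spectrally almost every $\l$. By \eqref{decay}, spectrally almost every $\l\in\I$ is therefore an eigenvalue. Since eigenvalues are countable, the spectrum in $\I$ is pure point. No eigenvalue lies in $\mathcal Z$, so \eqref{decay} holds for all eigenfunctions with eigenvalue in $\I$.

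It remains to show that $\I\subset\Sp(\AA^\e)$. Given $\l\in\I$, choose an inclusion $Y$ in the support of the law of $Y_0$, and an eigenvalue $\nu$ of it with $\varrho(\l/\nu)>0$. For $a$ near $\l/\nu$, the periodic medium with data $(Y,a)$ is almost surely a local limit of translates of the random medium. By strong resolvent convergence, its spectrum lies in $\Sp(\AA^\e)$. Its antiperiodic Bloch eigenvalues are continuous in $a$. As $\e\to0$ they converge to the eigenvalues of $-a\Delta_Y$, by monotone convergence of the forms on the unit cell. By the intermediate value theorem, for small $\e$ these Bloch eigenvalues cover a fixed neighbourhood of $\l$ as $a$ varies. Compactness of $\I$ completes the proof. \qed

\appendix
\section{Auxiliary results}

H\"older's inequality and the embedding $H^1(\square_n)\subset L^{4000}(\square_n)$ give, for every cell in $\square_n$,
\begin{equation}\label{sob}
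\|u\|^2_{L^2(\e\square_j)}\le C\e^2\eta^{-1}\|u\|^2_{H^1(\square_n)} .
\end{equation}

\begin{lemma}\label{avg}
Let $D_j$ be self-adjoint operators on $L^2(\e\square_j)$ that are i.i.d.\ up to translation, with $\P(\|D_j\|>x)\le Cx^{-2}$. Put $\bar D=\e^{-2}\E(D_j\1,\1)$. For small $\e$, with probability at least $1-C\eta$,
\[
\Bigl|\sum_{\e\square_j\subset\square_n}(D_ju,u)-\bar D\|u\|^2_{L^2(\square_n)}\Bigr|\le\e^{1/9}\|u\|^2_{H^1(\square_n)}\qquad\text{for all }u\in H^1(\square_n).
\]
\end{lemma}

\begin{proof}
Discard the operators with norm greater than $\e^{-1/8}$. This changes $\bar D$ by $O(\e^{1/8})$. By \eqref{sob} and Markov's inequality, with probability at least $1-C\eta$ it changes the sum by at most $C\e^{1/8}\eta^{-2}\|u\|_{H^1}^2$.

Divide $\square_n$ into rectangles made of cells, with sides comparable to $\e^{1/2}$. By the Poincar\'e inequality, replacing $u$ by its mean on each rectangle costs at most $C\e^{1/2-1/8}\|u\|_{H^1}^2$. By Hoeffding's inequality, the average of $\e^{-2}(D_j\1,\1)$ over a rectangle is within $\e^{1/8}$ of its expectation, except with probability $2\exp(-c\e^{-1/2})$. A union bound over the rectangles concludes the proof.
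\end{proof}

\begin{lemma}\label{weg}
Let $\l$ lie in a fixed compact subset of $(0,\infty)$, and let $\e$ be small.

(i) If $\Lambda$ is a box or $\R^2$, then every $\psi$ in the domain of $\AA^\e_\Lambda$ satisfies
\[
\|\psi\|\le C\e\|\nabla\psi\|_{L^2(O^\e)}+C\|(\AA^\e_\Lambda-\l)\psi\| .
\]

(ii) For a box of radius $L\ge1$ and $s>0$, one has $\P(\dist(\l,\Sp\AA^\e_\Lambda)\le s)\le Cs(L/\e)^4$.
\end{lemma}

\begin{proof}
(i) Put $f=(\AA^\e_\Lambda-\l)\psi$, and let $u$ be the step function formed by the cell averages of $\tilde\psi$. The energy identity gives $\|\nabla\tilde\psi\|\le C(\|\psi\|+\|f\|)$. By the Poincar\'e inequality,
\[
\|\psi-u\|\le C\e\bigl(\|\nabla\psi\|_{L^2(O^\e)}+\|\psi\|+\|f\|\bigr).
\]
Choose a smooth function $\varphi$ supported in $O^\e$, with mean one on each cell and with $|\varphi|+\e|\nabla\varphi|\le C$. Testing the equation with $u\varphi$ gives
\[
\l\|u\|^2\le C\|u\|\bigl(\e\|\nabla\psi\|_{L^2(O^\e)}+\|f\|+\|\psi-u\|\bigr).
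\]
The two bounds imply (i).

(ii) We may assume that $s$ is small. Condition on the sets $Y_j$. The eigenvalues $\l_k$ of $\AA^\e_\Lambda$ are locally Lipschitz and non-decreasing in each $a_j$. At points of differentiability,
\[
\sum_j\partial_{a_j}\l_k=\e^2\|\nabla\psi\|^2_{L^2(O^\e)}
\]
for some normalised eigenfunction $\psi$. By (i), this sum is at least $c$ if $|\l_k-\l|\le s$. Integrating first in $a_j$, we obtain
\[
\P(|\l_k-\l|\le s)\le C\sum_j\E\bigl[\1_{\{|\l_k-\l|\le s\}}\partial_{a_j}\l_k\bigr]\le Cs(L/\e)^2 .
\]
Since $A^\e\ge c\e^2$, only $C(L/\e)^2$ values of $k$ can contribute.
\end{proof}

\end{document}
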